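\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HZ}{H\mathbb{Z}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\wt}{\widetilde}
\newcommand{\inter}{\operatorname{int}}

\title{Trembles, Small Worlds, and Stability in Finite Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which sets of equilibria of an arbitrary finite game can be selected by a solution concept that is robust to trembles and invariant under embedding in larger games. A closed set contains such a solution exactly when the projection from the nearby graph of perturbed equilibria is essential in stable cohomotopy. If products of solutions of independent games must also be solutions, the criterion becomes essentiality in some Morava $K$-theory. Neither genericity nor a bound on the number of players is assumed. The proof converts the failure of essentiality into admissible trembles, generated by optimizing outside players, and then applies the nilpotence theorem. An example built from the Adams map shows that these axioms, even together with connectedness, admissibility, backward induction, and forward induction, do not imply stability in the sense of Mertens.
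\end{abstract}

\maketitle

{\noindent\small\textbf{Keywords:} strategic stability; trembling-hand perfection; small worlds; axiomatic equilibrium selection; nilpotence theorem.}

\smallskip

{\noindent\small\textbf{AMS 2020:} 91A11, 91A10, 55N20, 14P10.}

\section{Introduction}

Strategic stability, introduced by Kohlberg and Mertens \cite{KM}, strengthens Selten's trembling-hand perfection \cite{Selten}. A set of equilibria is required to survive every small tremble, rather than one suitably chosen sequence. The resulting sets may be disconnected and may violate backward induction. Hillas \cite{Hillas} addressed these defects by perturbing the entire best-reply correspondence. Mertens \cite{M89,M91,M92} required the graph of perturbed equilibria to project onto the space of trembles in a homologically nontrivial way. His solutions satisfy the requirements of \cite{KM}, as well as a small worlds axiom and a decomposition axiom.

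The converse problem is to derive this topological condition from game-theoretic requirements. For generic extensive-form games, Govindan and Wilson derived stability from backward induction and invariance axioms, first for two players \cite{GW12} and recently for any number of players \cite{GW25}. Less is known for arbitrary games. In \cite{GW06} they obtain the original condition of Kohlberg and Mertens from invariance and a strong form of backward induction. In \cite{GW08} they show that robustness to all perturbations of the best-reply correspondence, in all larger games, is characterized by a stable form of homotopic essentiality, which they call metastability. They also point out that the homological condition yields a stronger decomposition property. To our knowledge, two questions have remained open for arbitrary games. Can essentiality be derived from ordinary trembles and invariance? Does decomposition then force its homological form? We show that the answers are yes and no, respectively, and we identify what decomposition does force.

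Our construction has a parallel in the notion of admissible tremble introduced for mean field games by Campi, Di Persio and Zorzi \cite{CDZ}, whose term we borrow. They do not allow a perturbation to be prescribed freely. It must be feasible behavior in the environment that it generates, and they construct it as a self-consistent mixture of an exact optimal response and a small perturbing component. We use similar mixtures to refute stability. If a set is inessential, then it is destroyed by a tremble that depends on the equilibrium being played. This is not a perturbation in the sense of Kohlberg and Mertens. We make it admissible by adding outside players, one of whom supplies an exact best reply for each original player while others steer the perturbing component. A constant tremble of the larger game then produces the required self-consistent tremble of the original game.

Several ingredients are borrowed. Strategies whose outcome is controlled by outsiders appear in \cite{GW12}. Computing with equilibria is a standard device \cite{Bubelis,DGP}, and Levy \cite{Levy} used it to represent semialgebraic functions. A single larger game has to work for all small trembles, which we achieve through Hardt's triviality theorem. For payoff perturbations, related characterizations in terms of the index are given in \cite{GW05,PP}.

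Our first result states that a closed set survives all small trembles in all larger games if and only if it is essential in stable cohomotopy. The second states that all its Cartesian powers have this property if and only if it is essential in some Morava $K$-theory. Each of these theories yields a solution concept with connected, admissible solutions that satisfy backward and forward induction. The two extreme cases are the rational and mod $p$ conditions of Mertens. Our last result exhibits an intermediate solution that contains no Mertens-stable set. We take robustness to trembles as an axiom, which is more than the backward induction assumed in \cite{GW12,GW25}. Remark~\ref{rem:bi} explains why something more is needed for nongeneric games.

Section~\ref{sec:framework} introduces perturbed games, embeddings, and the axioms. Section~\ref{sec:essential} defines essential sets and states the main results. Sections~\ref{sec:first} and~\ref{sec:second} prove the two characterizations. Section~\ref{sec:example} contains the example, and Section~\ref{sec:conclusion} discusses what remains open. The appendices prove the auxiliary results on essential maps and on computation by outsiders.

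\section{Perturbed games and embeddings}
\label{sec:framework}

This section fixes the class of perturbations, the class of larger games, and the axioms.

\subsection{Notation and game data}

A finite game $G$ has a player set $N$, pure strategy sets $A_i$, mixed strategy simplices $\Sigma_i$, and payoff functions $G_i$ on $\Sigma:=\prod_i\Sigma_i$. Payoffs are multi-affine, that is, affine in the strategy of each player. Let $v_i(\sigma)\in\R^{A_i}$ be the vector of payoffs of the pure strategies of player $i$ against $\sigma$. Set $D:=\sum_i|A_i|$ and $I:=[0,1]$. The game $G\otimes G'$ consists of $G$ and $G'$ played independently by disjoint sets of players.

A \emph{tremble} is a vector $\eta\in\R_+^D$ with $\sum_a\eta_i(a)<1$ for every $i$. All bounds on trembles below are taken small enough for this to hold. The set of equilibria of the perturbed game is
$$
E(\eta):=\{\sigma\in\Sigma:\ \sigma_i-\eta_i\text{ is nonnegative and supported on best replies to }\sigma\text{ for all }i\}.
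$$
The graph of $E$ is closed and semialgebraic. An equilibrium is \emph{perfect} if it is a limit of points of $E(\eta)$ as $\eta\to0$ through strictly positive trembles. It is \emph{proper} \cite{Myerson} if it is a limit, as $\delta\to0$, of completely mixed profiles such that $\sigma_i(a)\le\delta\sigma_i(a')$ whenever $v_i(\sigma)(a)<v_i(\sigma)(a')$.

Neighborhoods of closed subsets of $\Sigma$ are always taken closed and semialgebraic. There are arbitrarily small neighborhoods of this kind.

\begin{definition}[Robust set]
A closed set $C\subset\Sigma$ is robust if, for every neighborhood $U$ of $C$, there is $\varepsilon>0$ such that $E(\eta)\cap U\neq\emptyset$ for all $\eta\in[0,\varepsilon]^D$.
\end{definition}

Since the graph of $E$ is closed, it is equivalent to test only strictly positive trembles. The stable sets of \cite{KM} are the minimal robust sets of equilibria.

\subsection{Embeddings}

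\begin{definition}[Embedding]
Let $\wt G$ be a game with player set $N\sqcup O$, whose members are called insiders and outsiders. Let $O_i\subset O$, $i\in N$, be pairwise disjoint, and let
$$
f_i:\wt\Sigma_i\times\prod_{o\in O_i}\wt\Sigma_o\to\Sigma_i
$$
be multi-affine. Write $f:=(f_i)_{i\in N}:\wt\Sigma\to\Sigma$. The pair $(\wt G,f)$ embeds $G$ if:
\begin{enumerate}
\item $f_i(\cdot,\omega)$ is onto for every $i\in N$ and every profile $\omega$ of the outsiders;
\item $\wt G_i=G_i\circ f$ for every $i\in N$.
\end{enumerate}
\end{definition}

Thus the outsiders change neither the feasible strategies nor the payoffs of the insiders. This is the notion of \cite{GW12}, with the restriction that different insiders are affected by different outsiders. It covers the addition of duplicate strategies and the small worlds of \cite{M92}. Compositions and products of embeddings are embeddings, and $G\otimes G'$ embeds $G$ through the projection.

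\begin{lemma}[Projection of perturbed equilibria]
\label{lem:embedding}
Let $(\wt G,f)$ embed $G$, and let $\omega$ be the outsiders' part of a profile $\wt\sigma$.
\begin{enumerate}
\item For each $a\in A_i$, some pure strategy of $\wt G$ is sent to $a$ whatever the outsiders do. We fix one, call it direct, and identify it with $a$.
\item A pure strategy $\wt a$ of insider $i$ is a best reply to $\wt\sigma$ if and only if $f_i(\wt a,\omega)$ is supported on best replies to $f(\wt\sigma)$.
\item If $\wt\sigma\in\wt E(\wt\eta)$, then $f(\wt\sigma)\in E(\eta)$, where $\eta_i:=\sum_{\wt a}\wt\eta_i(\wt a)f_i(\wt a,\omega)$. In particular, $f$ maps perfect equilibria to perfect equilibria.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a completely mixed $\omega$. The affine surjection $f_i(\cdot,\omega)$ sends some vertex $\wt a$ to the vertex $a$. Since $f_i(\wt a,\omega)$ is an average with positive weights over the pure profiles of the outsiders, each term equals $a$. This proves (1). The payoff of $\wt a$ is the payoff of $f_i(\wt a,\omega)$ against $f(\wt\sigma)$, so (1) gives (2). Applying (2) to the support of $\wt\sigma_i-\wt\eta_i$ gives (3), and $\eta$ is strictly positive whenever $\wt\eta$ is.
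\end{proof}

\subsection{The axioms}

A \emph{solution concept} $\Sol$ assigns to every finite game $G$ a nonempty collection $\Sol(G)$ of nonempty closed sets of Nash equilibria, called solutions.

\begin{assumption}[Axioms]
We consider the following requirements on $\Sol$.
\begin{enumerate}
\item[\textnormal{(A1)}] \emph{Trembles.} Every solution is robust.
\item[\textnormal{(A2)}] \emph{Small worlds.} If $(\wt G,f)$ embeds $G$, then $\Sol(G)=\{f(\wt C):\wt C\in\Sol(\wt G)\}$.
\item[\textnormal{(A3)}] \emph{Decomposition.} If $C\in\Sol(G)$ and $C'\in\Sol(G')$, then $C\times C'\in\Sol(G\otimes G')$.
\item[\textnormal{(A4)}] \emph{Connectedness, admissibility, backward induction.} Every solution is a connected set of perfect equilibria and contains a proper equilibrium.
\item[\textnormal{(A5)}] \emph{Dominance and forward induction.} If a pure strategy is weakly dominated, or is a best reply to no point of a solution $C$, then $C$ contains a solution of the game obtained by deleting that strategy.
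\end{enumerate}
\end{assumption}

Only (A1)--(A3) are used to derive essentiality. The last two axioms will be verified for the concepts that we construct.

\section{Essential sets}
\label{sec:essential}

This section defines the topological conditions that correspond to the axioms and states the main results.

\subsection{Essential maps}

Throughout, $h$ is one of the following multiplicative cohomology theories: stable cohomotopy $\Sph$, integral cohomology $\HZ$, or a Morava $K$-theory $K(p,n)$, where $p$ is a prime and $0\le n\le\infty$. Here $K(p,0)$ is rational cohomology and $K(p,\infty)$ is mod $p$ cohomology. For $0<n<\infty$, the coefficient ring of $K(p,n)$ is $\mathbb F_p[v,v^{-1}]$, with $v$ of degree $\pm2(p^n-1)$. Each theory receives a natural multiplicative map from $\Sph$. The theories $K(p,n)$ satisfy the K\"unneth formula over a graded field, so external products of nonzero classes are nonzero; see \cite{Ravenel}. Compact semialgebraic pairs are triangulable \cite[Theorem~9.2.1]{BCR}, so excision applies to them without further conditions.

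For a full-dimensional convex polytope $Q\subset\R^D$, let $\iota_Q\in h^D(\R^D,\R^D\setminus\inter Q)$ be the standard generator.

\begin{definition}[Essential map]
Let $X$ be compact and semialgebraic, and let $\pi:X\to\R^D$ be continuous and semialgebraic. Set $X_Q:=\pi^{-1}(Q)$ and $\partial X_Q:=\pi^{-1}(\partial Q)$. The class of $X$ over $Q$ is
$$
\pi^*\iota_Q\in h^D(X_Q,\partial X_Q).
$$
We call $X$ $h$-essential over $Q$ if this class is nonzero.
\end{definition}

The quotient $X_Q/\partial X_Q$ is the one-point compactification of $\pi^{-1}(\inter Q)$. Hence $X$ may be replaced by the closure of $\pi^{-1}(\inter Q)$ without changing the class. The next two lemmas are standard, and are proved in Appendix~\ref{app:maps}.

\begin{lemma}[Basic properties]
\label{lem:basic}
Let $X$, $\pi$, and $Q$ be as above.
\begin{enumerate}
\item Let $(X',B)$ be a compact semialgebraic pair, and let $g:X'\to X$ be continuous with $\pi g(B)\cap\inter Q=\emptyset$. If $(\pi g)^*\iota_Q\neq0$ in $h^D(X',B)$, then $X$ is $h$-essential over $Q$.
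\item If $X$ is $h$-essential over $Q$, then it is $h$-essential over every full-dimensional convex polytope contained in $Q$, and over every face of $Q$ within its affine hull.
\item If $X$ is $h$-essential over $Q$, then every continuous map $\phi:X_Q\to Q$ agrees with $\pi$ at some point. In particular, $\pi(X_Q)=Q$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Fixed point transfer; cf.\ \cite{Dold}]
\label{lem:transfer}
Let $(X,B)$ be a compact semialgebraic pair, $K$ a convex polytope, and $\phi:X\times K\to K$ continuous and semialgebraic. Let $F:=\{(z,\omega):\phi(z,\omega)=\omega\}$, and let $F_B$ be its part over $B$. Then $h^*(X,B)\to h^*(F,F_B)$ is injective.
\end{lemma}

\subsection{The refinement}

For a closed semialgebraic set $U\subset\Sigma$, let
$$
X(U,\varepsilon):=\{(\eta,\sigma)\in[0,\varepsilon]^D\times U:\sigma\in E(\eta)\}.
$$
Its class is always taken with respect to the projection onto $[0,\varepsilon]^D$. By Lemma~\ref{lem:basic}, essentiality is preserved when $U$ increases or $\varepsilon$ decreases.

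\begin{definition}[Essential sets and $h$-stable sets]
A closed set $C\subset\Sigma$ is $h$-essential if, for every neighborhood $U$ of $C$, the set $X(U,\varepsilon)$ is $h$-essential for some $\varepsilon>0$. We define
$$
\Sol_h(G):=\{f(M):\ (\wt G,f)\text{ embeds }G,\ M\text{ is a minimal $h$-essential set of }\wt G\}.
$$
\end{definition}

By Lemma~\ref{lem:basic}(3), every $h$-essential set is robust. It is also $\Sph$-essential, and so is every closed set containing it.

\begin{remark}[Relation to Mertens stability]
\label{rem:mertens}
A Mertens-stable set \cite{M89,M91} is a Hausdorff limit of sets $Y_0=\{\sigma:(0,\sigma)\in Y\}$. Here $Y$ is a closed semialgebraic subset of the graph of $E$ that satisfies a connectedness condition. Its projection $(Y_P,\partial Y_P)\to(P,\partial P)$ must be nontrivial in homology or cohomology, with some coefficient group, where the polytope $P$ is a neighborhood of $0$ in $\R^D_+$.

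Every such set $C$ is $\HZ$-essential. Indeed, if the integral class of $Y$ over $P$ vanished, the projection would be trivial with all coefficients. Given a neighborhood $U$ of $C$, choose $Y$ with $Y_0\subset\inter U$. For small $\varepsilon$, the part of $Y$ over $[0,\varepsilon]^D$ lies in $X(U,\varepsilon)$, and Lemma~\ref{lem:basic} applies.
\end{remark}

\subsection{Main results}

The first theorem uses only trembles and small worlds.

\begin{theorem}[Trembles and small worlds]
\label{thm:first}
For a finite game $G$ and a closed set $C\subset\Sigma$, the following are equivalent.
\begin{enumerate}
\item The set $f^{-1}(C)$ is robust for every embedding $(\wt G,f)$ of $G$.
\item The set $C$ is $\Sph$-essential.
\item The set $C$ contains a solution of some concept satisfying \textnormal{(A1)} and \textnormal{(A2)}.
\end{enumerate}
\end{theorem}

The implication from (2) to (1) is in the spirit of \cite{GW08}. The new implication is the converse. The second theorem adds decomposition.

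\begin{theorem}[Decomposition]
\label{thm:second}
For a finite game $G$ and a closed set $C\subset\Sigma$, the following are equivalent.
\begin{enumerate}
\item For every $k\ge1$, the set $f^{-1}(C^k)$ is robust for every embedding $(\wt G,f)$ of $G^{\otimes k}$.
\item The set $C$ is $K(p,n)$-essential for some prime $p$ and some $0\le n\le\infty$.
\item The set $C$ contains a solution of some concept satisfying \textnormal{(A1)--(A3)}.
\end{enumerate}
Moreover, every concept $\Sol_{K(p,n)}$ satisfies \textnormal{(A1)--(A5)}.
\end{theorem}

\begin{theorem}[The axioms do not imply Mertens stability]
\label{thm:third}
There is a finite game, with two pure strategies per player, in which some solution of $\Sol_{K(3,1)}$ contains no Mertens-stable set, whatever the coefficient group.
\end{theorem}

The three theorems are proved in Sections~\ref{sec:first}, \ref{sec:second}, and~\ref{sec:example}.

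\section{Characterization under trembles and small worlds}
\label{sec:first}

We first show that essentiality is preserved by embeddings. We then express inessentiality by one feedback rule valid for all small trembles, and let outsiders implement it. Finally, we verify the axioms for $\Sol_h$.

\subsection{Invariance of essential sets}

\begin{proposition}[Invariance]
\label{prop:invariance}
Let $(\wt G,f)$ embed $G$.
\begin{enumerate}
\item If $\wt C$ is $h$-essential in $\wt G$, then $f(\wt C)$ is $h$-essential in $G$.
\item If $C$ is $h$-essential in $G$, then $f^{-1}(C)$ is $h$-essential in $\wt G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write a tremble of $\wt G$ as $(\eta',\zeta)\in\R^D\times\R^{D'}$. The first block concerns the direct strategies. The second concerns all other pure strategies, including those of the outsiders.

(1) Let $U$ be a neighborhood of $f(\wt C)$. For some $\varepsilon$, the set $\wt X(f^{-1}(U),\varepsilon)$ is essential, hence essential over the face $\zeta=0$. Over this face, Lemma~\ref{lem:embedding}(3) shows that $(\eta',\wt\sigma)\mapsto(\eta',f(\wt\sigma))$ takes values in $X(U,\varepsilon)$. Apply Lemma~\ref{lem:basic}(1).

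(2) Let $\wt U$ be a neighborhood of $f^{-1}(C)$. Choose a neighborhood $U$ of $C$ with $f^{-1}(U)\subset\wt U$, and choose $\varepsilon$ such that $X(U,\varepsilon)$ is essential. For a profile $\omega$ of the outsiders, set
$$
b_i(\zeta,\omega):=\sum_{\wt a\in\wt A_i\setminus A_i}\zeta_i(\wt a)f_i(\wt a,\omega),\qquad i\in N.
$$
Fix $\delta>0$ so small that every coordinate of $b$ is at most $\varepsilon-\delta$ for $\zeta\in[0,\delta]^{D'}$.

Given $(\eta,\sigma)\in X(U,\varepsilon)$, $\zeta\in[0,\delta]^{D'}$, and $\omega$, define $\wt\sigma$ as follows. The outsiders play $\omega$. Insider $i$ puts weight $\sigma_i-b_i$ on his direct strategies and $\zeta_i$ on the others. These weights sum to one, although some may be negative; payoffs are then extended multi-affinely. For each outsider $o$, let $\phi_o$ be the Euclidean projection of $\omega_o+\wt v_o(\wt\sigma)$ onto $\{\omega_o'\in\wt\Sigma_o:\omega_o'\ge\zeta_o\}$. Let $F$ be the set of $(\eta,\sigma,\zeta,\omega)$ with $\phi=\omega$. Let $\partial F$ be its part over the boundary of $[0,\varepsilon]^D\times[0,\delta]^{D'}$.

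By the suspension isomorphism and Lemma~\ref{lem:transfer}, the map $(\eta,\zeta)$ pulls the generator back to a nonzero class in $h^{D+D'}(F,\partial F)$. For every $\lambda\in I$, the map $(\eta-\lambda b,\zeta)$ sends $\partial F$ outside $(0,\delta)^{D+D'}$. Therefore $F$, with the map $(\eta-b,\zeta)$, is essential over $[0,\delta]^{D+D'}$.

Over this cube, $\wt\sigma\ge(\eta-b,\zeta)\ge0$ and $f(\wt\sigma)=\sigma\in U$. The excess of $\wt\sigma_i$ over the tremble is $\sigma_i-\eta_i$, placed on direct strategies, and is thus supported on best replies. The outsiders satisfy the corresponding condition because $\phi=\omega$. Hence $\wt\sigma\in\wt E(\eta-b,\zeta)\cap\wt U$, and Lemma~\ref{lem:basic}(1) shows that $\wt X(\wt U,\delta)$ is essential.
\end{proof}

\subsection{A feedback rule for all scales}

Fix a closed semialgebraic set $U\subset\Sigma$ and rescale the graph:
$$
X_t:=\{(x,\sigma)\in I^D\times U:\sigma\in E(tx)\},\qquad
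\partial X_t:=\{(x,\sigma)\in X_t:x\in\partial I^D\}.
$$
Hardt's theorem \cite[Theorem~9.3.2]{BCR} states that a semialgebraic family, together with finitely many subfamilies, is semialgebraically trivial over each piece of a finite semialgebraic partition of the parameter space. It provides $t_U>0$ and homeomorphisms
\begin{equation}
\label{eq:hardt}
\theta_t:(X_{t_U},\partial X_{t_U})\to(X_t,\partial X_t),\qquad 0<t\le t_U,
\end{equation}
such that $\theta_{t_U}$ is the identity and $(t,z)\mapsto(t,\theta_t(z))$ is a semialgebraic homeomorphism. By homotopy invariance, $\theta_t^*$ carries the class of $X_t$ to the class of $X_{t_U}$.

A \emph{lattice polynomial} is a function built from the coordinates and real constants by finitely many sums, products, maxima, and minima. For $x\in I^d$ with $d\ge D$, let $x'$ denote its first $D$ coordinates.

\begin{proposition}[Feedback rule]
\label{prop:feedback}
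Suppose that $C$ is not $\Sph$-essential. Then there are a neighborhood $U$ of $C$, an integer $d\ge D$, and lattice polynomials $L_1,\dots,L_d$ in $(t,x,\sigma)$ with the following property. For $0<t\le t_U$, no pair $(x,\sigma)\in I^d\times U$ satisfies both $\sigma\in E(tx')$ and
\begin{equation}
\label{eq:feedback}
L_j(t,x,\sigma)>0\ \Rightarrow\ x_j=0,\qquad
L_j(t,x,\sigma)<0\ \Rightarrow\ x_j=1,\qquad j=1,\dots,d.
\end{equation}
\end{proposition}

\begin{proof}
\emph{One scale.} Choose $U$ such that the class of $X(U,\varepsilon)$ vanishes for all $\varepsilon$. Let $d=D+k$ and $Z_t:=X_t\times I^k$, viewed as a subset of $I^d\times U$. Let $\partial Z_t$ be its part with $x\in\partial I^d$. Write $Z:=Z_{t_U}$, extend $\theta_t$ by the identity of $I^k$, and take $k$ so large that $\dim Z\le2d-4$. In the exact sequence
$$
\Sph^{d-1}(Z)\to\Sph^{d-1}(\partial Z)\to\Sph^{d}(Z,\partial Z),
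$$
the class of $x:\partial Z\to\partial I^d$ is sent, up to sign, to the $k$-fold suspension of the class of $X_{t_U}$. This is zero. By the Freudenthal theorem, the first two groups are the sets of homotopy classes of maps into $\partial I^d$. The homotopy extension property therefore gives a continuous map $Z\to\partial I^d$ that equals $x$ on $\partial Z$.

Let $c$ be the center of $I^d$. Subtracting $c$ and approximating uniformly, we obtain a polynomial map $\xi^0:Z\to\R^d\setminus\{0\}$ with $|\xi^0-(x-c)|<1/2$ on $\partial Z$.

\emph{All scales.} By triangulation, there is a semialgebraic retraction $r$ of $Z\times[0,2]$ onto $(Z\times\{0\})\cup(\partial Z\times[0,2])$. On the latter set define $H_t(z,0):=\xi^0(z)$ and, for $z\in\partial Z$,
$$
H_t(z,s):=
\begin{cases}
(1-s)\xi^0(z)+s\,(x(z)-c), & 0\le s\le1,\\
x\bigl(\theta_{t_U+(s-1)(t-t_U)}(z)\bigr)-c, & 1\le s\le2.
\end{cases}
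$$
This map never vanishes, since $|x-c|\ge1/2$ on $\partial I^d$. Set $\xi(t,\theta_t(z)):=H_t(r(z,2))$. Then $\xi$ is a continuous, semialgebraic, nowhere vanishing map on
$$
\mathcal Z:=\{(t,z):0<t\le t_U,\ z\in Z_t\},
$$
and $\xi=x-c$ whenever $x\in\partial I^d$.

\emph{Signs.} The set $\mathcal Z$ is closed in the open half-space $\{t>0\}$. Hence the complement in this half-space of $\{(t,z)\in\mathcal Z:\xi_j\le0\}$ is open and semialgebraic. By the finiteness theorem \cite[Theorem~2.7.2]{BCR}, it is a finite union of sets defined by finitely many strict polynomial inequalities. It thus has the form $\{L_j^+>0\}$, where $L_j^+$ is a maximum of minima of polynomials. Define $L_j^-$ in the same way from $-\xi_j$. Then
$$
L_j:=\max(L_j^+,0)-\max(L_j^-,0)
$$
has the same sign as $\xi_j$ on $\mathcal Z$.

Suppose that a point of $\mathcal Z$ satisfies \eqref{eq:feedback}, and choose $j$ with $\xi_j\ne0$. If $\xi_j>0$, then $x_j=0$. Thus $x\in\partial I^d$ and $\xi_j=-1/2$, a contradiction. The case $\xi_j<0$ is symmetric.
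\end{proof}

\subsection{Admissible trembles}

We now generate the tremble $tx'$ and the rule \eqref{eq:feedback} by optimizing behavior.

\begin{proposition}[Realization of the feedback rule]
\label{prop:realization}
In the setting of Proposition~\ref{prop:feedback}, there are an embedding $(\wt G,f)$ and a vector $\wt\eta$ with entries in $\{0,1\}$ such that
$$
\wt E(t\wt\eta)\cap f^{-1}(U)=\emptyset\qquad\text{for all }0<t\le t_U.
$$
\end{proposition}

\begin{proof}
\emph{The game.} We add the following outsiders.
\begin{enumerate}
\item A \emph{clock}, with actions $0$ and $1$, for whom action $0$ is strictly dominant. Let $\tau$ be his probability of action $1$.
\item For $j=1,\dots,d$, a \emph{dial} with actions $0$ and $1$, who plays $1$ with probability $x_j$. The first $D$ dials are indexed by the pairs $(i,a)$ with $a\in A_i$.
\item For each $i\in N$, a \emph{shadow} with pure strategy set $A_i$ and mixed strategy $\rho_i$.
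\end{enumerate}
Insider $i$ keeps his strategies $A_i$, on which $f_i$ is the identity. For each $a\in A_i$, he receives a new strategy $m_{i,a}$ with
\begin{equation}
\label{eq:mixture}
f_i(m_{i,a},\omega):=x_{i,a}\,e_a+(1-x_{i,a})\,\rho_i,
\end{equation}
where $e_a$ is the vertex $a$ of $\Sigma_i$. Write $\sigma:=f(\wt\sigma)$. Insider $i$ has payoff $G_i(\sigma)$, and his shadow has payoff $G_i(\rho_i,\sigma_{-i})$. Both are multi-affine, because the maps $f_i$ depend on disjoint sets of players.

Each coordinate of $(\tau,x,\sigma)$ is multi-affine. By Lemma~\ref{lem:circuit}, we can add further outsiders so that, whenever they play best replies,
$$
L_j(\tau,x,\sigma)=\ell_j,\qquad j=1,\dots,d,
$$
where $\ell_j$ is an affine function of the strategy of one of them. Dial $j$ has payoff $-x_j\ell_j$. This defines an embedding. Let $\wt\eta$ equal $1$ on every $m_{i,a}$ and on action $1$ of the clock, and $0$ elsewhere.

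\emph{Its perturbed equilibria.} Let $\wt\sigma\in\wt E(t\wt\eta)$. Then $\tau=t$, and all outsiders other than the clock play exact best replies. Hence \eqref{eq:feedback} holds, and each $\rho_i$ is supported on best replies to $\sigma$. By Lemma~\ref{lem:embedding}(2) and \eqref{eq:mixture},
$$
\sigma_i=t\sum_{a}x_{i,a}e_a+t\sum_a(1-x_{i,a})\rho_i+\beta_i,
$$
where $\beta_i\ge0$ is supported on best replies to $\sigma$. Thus $\sigma\in E(tx')$, and Proposition~\ref{prop:feedback} gives $\sigma\notin U$.
\end{proof}

\subsection{Verification of the axioms}

The arguments for (A4) and (A5) adapt those of Mertens \cite{M89}.

\begin{proposition}[Properties of $\Sol_h$]
\label{prop:concept}
For every $h$, the assignment $\Sol_h$ is a solution concept satisfying \textnormal{(A1)}, \textnormal{(A2)}, \textnormal{(A4)}, and \textnormal{(A5)}. Its solutions are $h$-essential, and every $h$-essential set contains one of them.
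\end{proposition}

\begin{proof}
\emph{Existence and \textnormal{(A1)}.} The set $E(\eta)$ is the fixed point set of the map that projects $\sigma+v(\sigma)$ onto $\{\sigma'\in\Sigma:\sigma'\ge\eta\}$. By Lemma~\ref{lem:transfer}, $\Sigma$ is essential. A neighborhood of the intersection of a chain of compact sets is a neighborhood of one of them. By Zorn's lemma, every essential set therefore contains a minimal one, which belongs to $\Sol_h(G)$. By Proposition~\ref{prop:invariance}(1), all members of $\Sol_h(G)$ are essential, hence robust.

\emph{Connectedness and admissibility.} Let $M$ be a minimal essential set. Suppose that it is a disjoint union of two nonempty closed sets. These have disjoint neighborhoods whose classes vanish for all $\varepsilon$. The class of their union then vanishes too, a contradiction.

Let $M'$ be the set of perfect equilibria in $M$, and let $U'$ be a neighborhood of $M'$. By compactness, there are a neighborhood $U$ of $M$ and $\varepsilon>0$ such that $E(\eta)\cap U\subset U'$ for all $\eta\in(0,\varepsilon)^D$. The class depends only on the part of the graph over the open cube, so $M'$ is essential and $M'=M$. Both properties pass to the sets $f(M)$, by continuity and Lemma~\ref{lem:embedding}(3).

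\emph{Backward induction.} Let $C$ be essential, let $U$ be a neighborhood of $C$, and let $\delta$ be small. Let $\eta_i^\lambda(\sigma)$ be the average of the permutations $q$ of $(\delta,\delta^2,\dots,\delta^{|A_i|})$, with weights proportional to $\exp(\lambda\, q\cdot v_i(\sigma))$. Lemma~\ref{lem:basic}(3) gives $\sigma\in U\cap E(\eta^\lambda(\sigma))$. Letting $\lambda\to\infty$ along a subsequence, we obtain $\sigma\in U\cap E(\eta)$, where $\eta_i$ is an average of permutations maximizing $q\cdot v_i(\sigma)$. If $v_i(\sigma)(a)<v_i(\sigma)(a')$, then
$$
\sigma_i(a)=\eta_i(a)\le\delta\eta_i(a')\le\delta\sigma_i(a').
$$
Letting $\delta\to0$ and shrinking $U$ gives a proper equilibrium in $C$.

\emph{Dominance and forward induction.} Let $a\in A_i$ and $C$ be as in (A5), and let $\Sigma^-:=\{\sigma:\sigma_i(a)=0\}$. Given a neighborhood $U^-$ of $C\cap\Sigma^-$ in $\Sigma^-$, choose a neighborhood $U$ of $C$ with $U\cap\Sigma^-\subset U^-$. We may assume that $a$ is a best reply to no completely mixed profile in $U$. Let $X'$ be the closure of the part of $X(U,\varepsilon)$ over the open cube. Then $\sigma_i(a)=\eta_i(a)$ on $X'$. For small $\varepsilon$, the set $X'$ is essential, hence essential over the face $\eta_i(a)=0$. Over that face it consists of perturbed equilibria of the reduced game that lie in $U^-$. So $C\cap\Sigma^-$ is essential in the reduced game and contains a solution.

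\emph{Small worlds.} Let $(\widehat G,\widehat f)$ embed $G$, with outsiders $\widehat O$. Since embeddings compose, $\widehat f$ maps solutions to solutions. Conversely, let $f(M)\in\Sol_h(G)$ come from an embedding $(\wt G,f)$ with outsiders $O$.

Construct a game $\overline G$ with players $N\sqcup O\sqcup\widehat O$, in which $i\in N$ has the pure strategies $\wt A_i\sqcup\widehat A_i$. Define $\wt g:\overline\Sigma\to\wt\Sigma$ by keeping the strategies of $O$ and those in $\wt A_i$, and by replacing $\widehat a\in\widehat A_i$ with the mixture $\widehat f_i(\widehat a,\cdot)$ of direct strategies. Define $\widehat g:\overline\Sigma\to\widehat\Sigma$ symmetrically. Then $f\wt g=\widehat f\widehat g$. Give the players in $N\sqcup O$ their payoffs in $\wt G$ composed with $\wt g$. Give those in $\widehat O$ their payoffs in $\widehat G$ composed with $\widehat g$. Then $(\overline G,\wt g)$ embeds $\wt G$ and $(\overline G,\widehat g)$ embeds $\widehat G$.

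By Proposition~\ref{prop:invariance}, $\wt g^{-1}(M)$ contains a minimal essential set $\overline M$, and $\wt g(\overline M)$ is an essential subset of $M$. Hence $\wt g(\overline M)=M$. Thus $\widehat g(\overline M)$ is a solution of $\widehat G$ whose image is $f(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
If $C$ is not $\Sph$-essential, Proposition~\ref{prop:realization} shows that $f^{-1}(C)$ is not robust for some embedding. Thus (1) implies (2). Proposition~\ref{prop:concept}, with $h=\Sph$, shows that (2) implies (3). Finally, suppose that (3) holds and let $(\wt G,f)$ embed $G$. By (A2), $f^{-1}(C)$ contains a solution of $\wt G$, so it is robust by (A1).
\end{proof}

\begin{remark}[Role of robustness]
\label{rem:bi}
In Theorem~\ref{thm:first}(1), robustness cannot be replaced by the requirement of containing a proper equilibrium. Consider the game
$$
\begin{array}{c|ccc}
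 & L & R & W\\\hline
T & 1,0 & 1,0 & 1,-1\\
M & 1,1 & 1,0 & 0,-1\\
B & 0,0 & 0,1 & 0,-1
\end{array}
$$
For positive trembles with $\eta_1(B)>\eta_1(M)$, the only best replies in equilibrium are $T$ and $R$. So $\{(T,L)\}$ is not robust.

Now take any embedding, with at most $m$ pure strategies per player. Restrict each player $j$ to the convex hull of the normalized permutations of $(1,\delta_j,\delta_j^2,\dots)$, where $\delta_2=\delta^{m+1}$ and $\delta_j=\delta$ for $j\neq2$. In an equilibrium $\wt\sigma$ of the restricted game, a worse strategy has at most $\delta_j$ times the weight of a better one. Limits as $\delta\to0$ are therefore proper. For $\sigma=f(\wt\sigma)$ we have $0<\sigma_2(W)\le m\delta^{m+1}$ and $\wt\sigma_1(M)\ge\delta^{m-1}/2$. Any strategy of player $1$ that yields $B$ with probability above $\sigma_2(W)$ is worse than the direct strategy $M$. Hence, for small $\delta$,
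$$
\sigma_1(B)\le m\delta\,\wt\sigma_1(M)+\sigma_2(W)<\wt\sigma_1(M)\le\sigma_1(M).
$$
The only best replies are then $T$ and $L$. So $(T,L)$ is the image of a proper equilibrium in every embedding.
\end{remark}

\section{Characterization under decomposition}
\label{sec:second}

The graph of perturbed equilibria of $G\otimes G'$ is the product of the two graphs. Consequently, the class associated with $U\times U'$ is the external product of the classes associated with $U$ and $U'$. This section determines when such products remain nonzero.

\subsection{Products of solutions}

\begin{proposition}[Products]
\label{prop:product}
Let $h=K(p,n)$. Products of $h$-essential sets are $h$-essential, and products of minimal ones are minimal. In particular, $\Sol_h$ satisfies \textnormal{(A3)}.
\end{proposition}

\begin{proof}
Every neighborhood of $C\times C'$ contains a product of neighborhoods, so the first claim follows from the K\"unneth formula.

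Let $M$ and $M'$ be minimal. A proper closed subset of $M\times M'$ is contained in $(M_0\times M')\cup(M\times M_0')$ for some proper closed subsets $M_0\subset M$ and $M_0'\subset M'$. These have neighborhoods $U_0$ and $U_0'$, possibly empty, whose classes vanish for all $\varepsilon$. Write $X:=X(\Sigma,\varepsilon)$ and $X_0:=X(U_0,\varepsilon)$, and define $X'$ and $X_0'$ similarly for $G'$. The class of $X$ lifts to $h^D(X,\partial X\cup X_0)$, and the class of $X'$ lifts in the same way. Their external product therefore restricts to zero on $(X_0\times X')\cup(X\times X_0')$. This is the graph over the neighborhood $(U_0\times\Sigma')\cup(\Sigma\times U_0')$ of the given subset, which is thus not essential.

Since products of embeddings are embeddings, (A3) follows.
\end{proof}

\subsection{Nilpotence}

We use the nilpotence theorem of Devinatz, Hopkins and Smith \cite{DHS}, in the form given in \cite[Theorem~3(iii)]{HS}:
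\begin{quote}
If a map from a finite spectrum to a $p$-local spectrum induces zero in $K(p,n)$-homology for every $0\le n\le\infty$, then one of its smash powers is null.
\end{quote}

\begin{lemma}[Nilpotent classes]
\label{lem:nilpotence}
Let $(X,B)$ be a compact semialgebraic pair and $u\in\Sph^D(X,B)$. If the image of $u$ in every $K(p,n)$ is zero, then some external power $u^{\times k}$ is zero.
\end{lemma}

\begin{proof}
By Spanier--Whitehead duality, $u$ is a map from the sphere spectrum to a finite spectrum. This map induces zero in every $K(p,n)$-homology. For each prime $p$, the theorem shows that some power of $u$ vanishes after localization at $p$, and is hence annihilated by an integer prime to $p$. The annihilators of the classes $u^{\times k}$ form an increasing sequence of ideals of $\mathbb Z$. Their union lies in no maximal ideal, so it contains $1$.
\end{proof}

\begin{proposition}[Detection by a single theory]
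\label{prop:detection}
If $C^k$ is $\Sph$-essential for every $k\ge1$, then $C$ is $K(p,n)$-essential for some $p$ and $n$.
\end{proposition}

\begin{proof}
For a neighborhood $U$ of $C$, let $u_U$ be the stable cohomotopy class of $X(U,t_U)$. Let $\mathcal K(U)$ be the set of Morava $K$-theories in which $u_U$ is nonzero, counting rational cohomology once. By \eqref{eq:hardt}, the same set is obtained at every scale $t\le t_U$. Hence $\mathcal K(U)$ decreases as $U$ shrinks. Applying \eqref{eq:hardt} in each factor, the hypothesis gives $u_U^{\times k}\ne0$ for all $k$. By Lemma~\ref{lem:nilpotence}, $\mathcal K(U)$ is nonempty.

We must find a theory that belongs to every $\mathcal K(U)$. If rational cohomology does, we are done. Otherwise some $u_U$ has finite order, so $\mathcal K(U)$ involves only finitely many primes. If $K(p,\infty)$ belongs to every $\mathcal K(U)$ for one of these primes, we are again done. Otherwise, shrink $U$ so that $\mathcal K(U)$ contains none of the theories $K(p,\infty)$.

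When $2(p^n-1)$ exceeds both $D$ and $\dim X(U,t_U)$, the Atiyah--Hirzebruch spectral sequence identifies the $K(p,n)$ class with the mod $p$ class, which is zero. So $\mathcal K(U)$ is finite. A downward directed family of nonempty subsets of a finite set has a common element.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second}]
Propositions~\ref{prop:concept} and~\ref{prop:product} prove the last assertion and show that (2) implies (3). If (3) holds, then $C^k$ contains a solution of $G^{\otimes k}$ by (A3), and Theorem~\ref{thm:first} gives (1). If (1) holds, then every $C^k$ is $\Sph$-essential by Theorem~\ref{thm:first}, and Proposition~\ref{prop:detection} gives (2).
\end{proof}

\section{A separating example}
\label{sec:example}

We show that every map from a finite polyhedron to a sphere arises from a set of equilibria. In the construction, some players are always indifferent, and others test whether their behavior matches certain ratios of mistake probabilities.

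Let $\alpha:V\to S^{d-1}$ be a continuous map from a nonempty finite polyhedron, with $d\ge2$. Its class is the pullback of the generator in reduced cohomology $\wt h^{d-1}(V)$. Let $Q:=[1/3,2/3]^d$. Up to homotopy, we may regard $\alpha$ as a piecewise linear map into $\partial Q$. Let $Y$ be the cone on $V$, and extend $\alpha$ conically to $\bar\alpha:Y\to Q$, sending the apex to the center. Then $\bar\alpha^{-1}(\partial Q)=V$, and the class of $Y$ over $Q$ is the suspension of the class of $\alpha$. Using $\bar\alpha$ for the first $d$ coordinates, embed $Y$ as a polyhedron in $[1/3,2/3]^{d+m}$ for some $m$. Write $y(z)$ for the first $d$ coordinates of $z\in\R^{d+m}$.

In the game $G_\alpha$, every player has actions $0$ and $1$, and a strategy is identified with the probability of action $1$. There are three groups of players.
\begin{enumerate}
\item There are $d+m$ players with payoff zero, whose profile is $z$.
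\item There are $2d$ players for whom action $0$ is strictly dominant, with strategies $\lambda_j$ and $\mu_j$, $j=1,\dots,d$.
\item There are $d$ testers. Tester $j$ has strategy $w_j$ and payoff
$$
w_j\bigl[(3z_j-1)\lambda_j+(3z_j-2)\mu_j\bigr].
$$
\end{enumerate}
Consider the set of equilibria
$$
C_\alpha:=\{z\in Y,\ \lambda=\mu=0,\ w_1=\dots=w_d=1/2\}.
$$

\begin{proposition}[Realization of a class]
\label{prop:example}
For every $h$ and $k\ge1$, the set $C_\alpha^k$ is $h$-essential if and only if the $k$-th external power of the class of $\alpha$ is nonzero in $h$.
\end{proposition}

\begin{proof}
\emph{Neighborhoods.} Triangulate $[1/4,3/4]^{d+m}$ so that $Y$, $y^{-1}(Q)$, and $y^{-1}(\partial Q)$ are subcomplexes. Taking derived neighborhoods in fine subdivisions, we obtain arbitrarily small polyhedral neighborhoods $Y'$ of $Y$ such that
$$
\bigl(Y'\cap y^{-1}(Q),\ Y'\cap y^{-1}(\partial Q)\bigr)
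$$
deformation retracts onto $(Y,V)$. For $0<\gamma<1/4$, the sets
$$
U:=\{z\in Y',\ \lambda_j,\mu_j\le\gamma,\ |w_j-1/2|\le\gamma\text{ for all }j\}
$$
form a neighborhood base of $C_\alpha$.

\emph{Perturbed equilibria.} Let $\varepsilon<\gamma$ and $\eta\in(0,\varepsilon)^D$. In any element of $E(\eta)$, the probabilities $\lambda_j$ and $\mu_j$ equal the corresponding coordinates of $\eta$. In $U$, each tester uses both actions with more than the minimal probability, so he must be indifferent. This means that
$$
z_j=\frac{\lambda_j+2\mu_j}{3(\lambda_j+\mu_j)},\qquad j=1,\dots,d.
$$
These are the only conditions for a point of $U$ to belong to $E(\eta)$.

\emph{The class.} The map $(\lambda_j,\mu_j)\mapsto(z_j,\max(\lambda_j,\mu_j))$ is a homeomorphism from $(0,\varepsilon)^2$ onto $(1/3,2/3)\times(0,\varepsilon)$. In these coordinates, the part of $X(U,\varepsilon)$ over the open cube is
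$$
\bigl(Y'\cap y^{-1}(\inter Q)\bigr)\times(0,\varepsilon)^{D-d}\times[1/2-\gamma,1/2+\gamma]^d.
$$
The projection is $y$ on the first factor and the identity on the second, and it ignores the third. Pass to one-point compactifications and contract the third factor. The class of $X(U,\varepsilon)$ becomes, up to sign, an iterated suspension of the class of $\alpha$. Taking products proves the claim for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
By a theorem of Adams \cite[Theorem~1.7]{Adams}, for a suitable large $d$ the Moore space $P:=S^{d-2}\cup_3e^{d-1}$ admits a map $\psi:V\to P$ from its fourfold suspension $V$ that induces an isomorphism in complex $K$-theory. Since $K(3,1)$ is a summand of mod $3$ $K$-theory, $\psi$ also induces an isomorphism in $K(3,1)$. Let $q:P\to S^{d-1}$ collapse the bottom cell, and set $\alpha:=q\circ\psi$.

The kernel of $q^*$ in $K(3,1)$ is the image of multiplication by $3$, which is zero. Hence the class of $\alpha$ is nonzero in $K(3,1)$. Its integral class is zero, because the cells of $V$ other than the base point have dimensions $d+2$ and $d+3$.

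By Proposition~\ref{prop:example}, $C_\alpha$ is $K(3,1)$-essential but not $\HZ$-essential. It contains a solution of $\Sol_{K(3,1)}$ by Proposition~\ref{prop:concept}. It contains no Mertens-stable set by Remark~\ref{rem:mertens}.
\end{proof}

\begin{remark}[Role of decomposition]
Let $\alpha:S^3\to S^2$ be the Hopf map. It is stably nontrivial, and its fourth smash power is stably null. Thus $C_\alpha$ survives all small trembles in every embedding, whereas $C_\alpha^4$ does not. The conditions in Theorems~\ref{thm:first} and~\ref{thm:second} are therefore different.

Both examples rely on the graph having dimension greater than $D$. When $\dim X(U,\varepsilon)\le D$, Hopf's theorem identifies its class in stable cohomotopy with its class in integral cohomology.
\end{remark}

\section{Conclusion}
\label{sec:conclusion}

In every finite game, the robustness condition of Kohlberg and Mertens becomes essentiality in stable cohomotopy once it is imposed in all larger games. The reason is that outsiders can turn a constant tremble into a self-consistent one. Decomposition leads to the Morava $K$-theories. These include the rational and mod $p$ conditions of Mertens, but they also admit solutions that contain no Mertens-stable set.

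We have not examined the player-splitting and ordinality properties for the concepts $\Sol_{K(p,n)}$, and we do not know a game-theoretic axiom that singles out $n=0$ and $n=\infty$. It would also be of interest to describe the sets that contain the image of a proper equilibrium in every embedding. By Proposition~\ref{prop:concept} and Remark~\ref{rem:bi}, they form a strictly larger class than the $\Sph$-essential sets.

\appendix

\section{Essential maps}
\label{app:maps}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
(1) The class $(\pi g)^*\iota_Q$ is the image under $g^*$ of a class in $h^D(X,\pi^{-1}(\R^D\setminus\inter Q))$. By excision, the latter is the class of $X$ over $Q$.

(2) If $Q'\subset Q$, then $\iota_{Q'}$ restricts to $\iota_Q$. Apply (1) to the pair $(X_Q,\partial X_Q)$ and the polytope $Q'$. Next, let $\Phi$ be a facet of $Q$, and let $\Psi$ be the union of the other facets. The composite of excision and the connecting map
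$$
h^{D-1}(\Phi,\partial\Phi)\cong h^{D-1}(\partial Q,\Psi)\to h^D(Q,\partial Q)
$$
is an isomorphism. By naturality, the class over $Q$ is, up to sign, the image of the class over $\Phi$. So the latter is nonzero. Lower-dimensional faces follow by induction.

(3) Suppose that $\phi$ and $\pi$ never agree. By compactness, we may push $\phi$ slightly into $\inter Q$. The ray from $\phi(z)$ through $\pi(z)$ leaves $Q$ at a point that depends continuously on $z$ and equals $\pi(z)$ on $\partial X_Q$. Hence $\pi$ is homotopic, relative to $\partial X_Q$, to a map into $\partial Q$, and its class vanishes. Surjectivity follows by taking $\phi$ constant.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Let $J\subset\R^k$ be a cube containing $K$ in its interior. Extend $\phi$ to $X\times J$ using the nearest-point retraction onto $K$. This does not change $F$.

Suppose that $u\in h^*(X,B)$ pulls back to zero on $(F,F_B)$. By excision, $u\times1\in h^*(X\times J,B\times J)$ vanishes on the pair $(F\cup(B\times J),B\times J)$. The polyhedron $F\cup(B\times J)$ is a deformation retract of an open neighborhood $\mathcal N$ in $X\times J$. Hence $u\times1$ lifts to $h^*(X\times J,\mathcal N)$.

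The map $(z,\omega)\mapsto\omega-\phi(z,\omega)$ defines a class in $\Sph^k(X\times J,(X\times J)\setminus F)$. By a linear homotopy, its restriction to $(X\times J,X\times\partial J)$ is the suspension class. The product of the two relative classes vanishes, since the open sets $\mathcal N$ and $(X\times J)\setminus F$ cover $X\times J$. This product restricts to the $k$-fold suspension of $u$. Therefore $u=0$.
\end{proof}

\section{Computation by outsiders}
\label{app:circuit}

The next lemma is a version of the gadgets in \cite{Bubelis,DGP,Levy}. The payoffs of the original players play no role in it, so they may depend on the added players.

\begin{lemma}[Lattice polynomials]
\label{lem:circuit}
Let $q_1,\dots,q_r$ be multi-affine functions of the strategies of finitely many players, and let $L$ be a lattice polynomial. One can add finitely many players, each with two actions, with the following property. There is an affine function $\ell$ of the strategy of one added player such that $\ell=L(q_1,\dots,q_r)$ at every profile in which all added players play best replies.
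\end{lemma}

\begin{proof}
Let $q$ be a multi-affine function of the strategies of the players already present. Add a \emph{register} and a \emph{checker}, who play action $1$ with probabilities $y$ and $w$. Their payoffs are $y(1/2-w)$ and $w(y-q)$, respectively. Suppose that both play best replies. If $y>q$, then $w=1$ and hence $y=0$. If $y<q$, then $w=0$ and hence $y=1$. In all cases,
$$
y=\min\{1,\max\{0,q\}\}.
$$
After an affine change of scale, the truncation of $q$ to any compact interval is therefore an affine function of a new register. All quantities involved are bounded, so taking a large interval stores $q$ itself.

We now argue by induction on the expression defining $L$. The inputs and constants can be stored directly. Given two stored quantities $a$ and $b$, copy them into distinct registers. Then $a+b$ and $ab$ are multi-affine and can be stored. Truncating $a-b$ to a large interval with left endpoint $0$ stores $\max(a-b,0)$. This gives $\max(a,b)=b+\max(a-b,0)$ and $\min(a,b)=a-\max(a-b,0)$.
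\end{proof}

\end{document}
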